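\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,dsfont}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\kk}{\Bbbk}
\newcommand{\cat}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\DD}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\LL}{\mathscr L}
\newcommand{\Sk}{\mathscr S}
\newcommand{\unit}{\mathds 1}
\newcommand{\mt}{\mathsf t}
\newcommand{\gm}{\mathsf g}
\newcommand{\qq}{\mathsf q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\tpi}{\tilde\pi}
\newcommand{\cob}{\mathbf{Cob}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
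\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Ver}{\operatorname{Ver}}
\newcommand{\Vect}{\operatorname{Vec}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\coev}{\operatorname{coev}}

\title{Skein (3+1)-TQFTs and the M\"uger Center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Costantino, Geer, Ha\"ioun and Patureau-Mirand extended the admissible skein modules of a ribbon category to a non-compact (3+1)-TQFT when the category is chromatic non-degenerate, and to a TQFT when it is chromatic compact. We determine exactly when these hypotheses hold, and we compute the resulting invariants. Over any algebraically closed field, the non-compact theory exists if and only if the M\"uger center is the category of (super) representations of a finite group $G$. It extends to all cobordisms if and only if $|G|$ is moreover invertible, which proves a conjecture recorded by D\'ecoppet and Ha\"ioun. The invariant of a closed 4-manifold is an Euler characteristic term times the sum of a bordism character over $G$-bundles or spin-$G$ structures. None of these theories, compact or not, detects exotic pairs. We also disprove the factorization conjecture of B\"arenz and Barrett for Crane--Yetter invariants.
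\end{abstract}

\section{Introduction}

Crane, Kauffman and Yetter~\cite{CKY} associated a (3+1)-dimensional theory to a ribbon fusion category. Its state spaces are skein modules. For a modular category its closed invariants are functions of the Euler characteristic $\chi$ and the signature $\sigma$. B\"arenz and Barrett~\cite{BB} showed that in general they also see the fundamental group, and proposed a formula for them.

Costantino, Geer, Ha\"ioun and Patureau-Mirand~\cite{CGHP} carried the construction over to non-semisimple categories. Their main theorem turns the admissible skein modules of a \emph{chromatic non-degenerate} category $\cat$ into a non-compact TQFT $\Sk_\cat$, and those of a \emph{chromatic compact} category into a TQFT defined on all cobordisms. Both hypotheses concern one endomorphism of the projective cover of the unit. This leaves the following question.
\begin{center}
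\it For which categories does the skein TQFT exist, and what does it compute?
\end{center}

The hypotheses were understood for fusion categories, for factorizable categories, for symmetric categories in characteristic zero, and in several examples~\cite{CGHP}. D\'ecoppet and Ha\"ioun~\cite{DH} record the conjecture that chromatic compactness is equivalent to separability of the M\"uger center, and they show by explicit computation that one family of categories is chromatic degenerate. We know of no earlier algebraic criterion for chromatic non-degeneracy, even a conjectural one.

\medskip
\textbf{The results.}
We answer both parts of the question, in every characteristic and for all the categories allowed in~\cite{CGHP}, abelian or not. Existence depends only on the M\"uger center $\EE$, as in the following table (Theorem~\ref{T:exist}). Here $G$ is an abstract finite group.
\begin{center}
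\begin{tabular}{lll}
M\"uger center & the category is & the skein modules give\\ \hline
not of the form $\Rep(G,z)$ & chromatic degenerate & no 1-handle maps\\
$\Rep(G,z)$, $|G|=0$ in $\kk$ & non-degenerate, not compact & only a non-compact TQFT\\
$\Rep(G,z)$, $|G|\neq0$ in $\kk$ & chromatic compact & a TQFT
\end{tabular}
\end{center}
Whenever the theory exists, its closed invariants are those of a gauge theory with group $G$ (Theorem~\ref{T:formula}). If the twist is trivial on $\EE$, there is a class $\beta\in H^4(G,\kk^\times)$ such that, for every closed connected 4-manifold $W$,
\begin{equation}\label{E:DW}
\dot\Sk_\cat(W)=\Delta_-^{(\chi+\sigma-2)/2}\,\Delta_+^{(\chi-\sigma-2)/2}
\sum_{\rho\colon\pi_1(W)\to G}\langle\rho^*\beta,[W]\rangle .
\end{equation}
The sum is the one of Dijkgraaf and Witten~\cite{DW}. Otherwise the sum runs over spin-$G$ structures.

For unitary fusion categories, a description of this kind is expected in the physics literature, where $\beta$ is the anomaly of a symmetry; see~\cite{BuB,CBVF}. The conjecture of B\"arenz and Barrett was recently proved for cyclic pointed categories by Brewis~\cite{Bre}, who reports the general case as open. We show that it holds exactly when $\beta=0$, and that it fails for a category with five simple objects (Section~\ref{SS:ss}).

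\medskip
\textbf{Dualizability and 4-TQFTs.}
D\'ecoppet~\cite{DecRel} proved that a finite braided tensor category with separable M\"uger center is fully dualizable in the Morita 4-category of finite braided pre-tensor categories. D\'ecoppet and Stroi\'nski~\cite[Corollary~1.4]{DS} proved the converse. Together with Theorem~\ref{T:exist}, this shows that a unimodular finite ribbon tensor category is chromatic compact exactly when it is fully dualizable, as anticipated in~\cite{CGHP}.

\medskip
\textbf{Detecting exotic pairs.}
By work of Reutter~\cite{Reu} and Ha\"ioun~\cite{Hai}, chromatic compact categories cannot detect exotic pairs; see also~\cite{RSP}. The remaining hope in~\cite{CGHP} was placed in categories that are chromatic non-degenerate without being chromatic compact. We rule these out as well (Corollary~\ref{C:exotic}). In fact a category is chromatic non-degenerate if and only if its invariant of $S^2\times S^2$ is non-zero. So the categories that escape the stabilization obstruction are precisely those for which the TQFT does not exist.

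\medskip
\textbf{The method.}
We first embed a chromatic category in a finite tensor category. We then divide the coend by the radical of its Hopf pairing and compare integrals. This quotient is the relative coend of~\cite{DecRel}, which extends Shimizu's work on non-degeneracy~\cite{Shi}, although we use only its definition. The comparison shows that gluing morphisms exist exactly when the coend of $\EE$ is a separable algebra, and we classify such $\EE$ using theorems of Deligne and of Etingof and Gelaki. Finally, transparent strands split the 4-manifold invariant into terms indexed by holonomies. Each term is invariant under surgery up to a fixed scalar.

We do not give an algebraic formula for the bordism character in general, and our evaluation formula concerns closed manifolds only. Whether the 2-handlebody invariants of chromatic degenerate categories detect exotic phenomena remains open.

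\section{Algebraic setting}

\subsection{Hypothesis on the category}\label{SS:hyp}

Let $\kk$ be an algebraically closed field of characteristic $p\geq0$. Manifolds are smooth and oriented. The category $\cat$ is a ribbon chromatic category as in~\cite[Section~2.1]{CGHP}. It is additive and idempotent complete, with finite-dimensional hom-spaces, and every non-zero morphism to its simple unit $\unit$ is an epimorphism. It has a projective generator $Q$, a non-degenerate m-trace $\mt$ on the ideal $\Proj$ of projective objects, and chromatic morphisms $\mathsf c_P\in\End(Q\otimes P)$. Every unimodular finite ribbon tensor category is an example.

We use the notation of~\cite{CGHP}. The projective cover of the unit comes with morphisms $\varepsilon\colon P_\unit\to\unit$ and $\eta\colon\unit\to P_\unit$ such that $\mt(\eta\varepsilon)=1$. The cutting morphism $\Lambda_P=\sum_ix_ix^i$ is formed from bases of $\Hom(\unit,P)$ and $\Hom(P,\unit)$ that are dual for $\mt$. It is natural in $P$, and $\Lambda_{P_\unit}=\eta\varepsilon$. A \emph{red circle} in a skein is a circle to be colored using a chromatic morphism, and any strand can be slid over it. A $0$-framed red meridian of a $P$-colored strand gives $\Delta_0^P\in\End(P)$. The $\pm1$-framed red unknots give scalars $\Delta_\pm$. We write $\nu$ for the scalar given by the $0$-framed red Hopf link.

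The category is \emph{chromatic non-degenerate} if $\Delta_0^{P_\unit}\neq0$. Equivalently, there is a \emph{gluing morphism} $\gm\in\End(P_\unit)$, that is, one with $\gm\Delta_0^{P_\unit}=\eta\varepsilon$. It is \emph{chromatic compact} if $\Delta_0^{P_\unit}=\zeta\eta\varepsilon$ with $\zeta\neq0$.

Let $\Sk_\cat(M)$ be the admissible skein module of a closed 3-manifold $M$. The space $\Sk_\cat(S^3)$ is a line, spanned by the graph $\Gamma_0$ joining $\eta$ to $\varepsilon$. A 4-handle acts by the m-trace. A 3-handle cuts the strands crossing its attaching sphere by means of $\Lambda_P$. A 2-handle adds its belt circle in red. A 1-handle joins a coupon $\varepsilon$ to a coupon $\eta$ through $\gm$.

\begin{theorem}[{\cite[Theorem~6.6]{CGHP}}]\label{T:CGHP}
If $\cat$ is chromatic non-degenerate, these maps define a symmetric monoidal functor $\Sk_\cat\colon\cob^{\mathsf{nc}}\to\Vect$ on the cobordisms all of whose components have non-empty source. If $\cat$ is chromatic compact, it extends to $\cob$, a $0$-handle creating $\zeta\Gamma_0$.
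\end{theorem}

For $W$ closed and connected, $\dot\Sk_\cat(W)$ is the value of $W\setminus B^4\colon S^3\to\varnothing$ on $\Gamma_0$. One has $\dot\Sk_\cat(S^2\times S^2)=\nu$ and $\dot\Sk_\cat(\pm\CP^2)=\Delta_\mp$.

\subsection{Reduction to tensor categories}

Let $\widehat\cat$ be the category of finite-dimensional right $\End(Q)$-modules, and let $h=\Hom(Q,-)\colon\cat\to\widehat\cat$. This is the usual candidate for an abelian envelope~\cite{BEO}. Its rigidity is left open in~\cite[Remark~2.8]{CGHP}. Related rigidity criteria are studied in~\cite{DS}; here the chromatic morphism gives a direct proof.

\begin{proposition}\label{P:env}
The category $\widehat\cat$ is a unimodular finite ribbon tensor category, and $h$ is a ribbon functor that restricts to an equivalence on projective objects. The categories $\cat$ and $\widehat\cat$ have the same morphisms $\Delta_0^P$, the same scalars $\Delta_\pm$ and $\nu$, and the same invariants of closed $4$-manifolds.
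\end{proposition}

\begin{proof}
The functor $h$ identifies $\Proj$ with the projective modules. The tensor product extends to a right exact one on $\widehat\cat$, and the braiding and twist extend by naturality. For $U,V\in\cat$, choose a presentation $P'\to P\to V\to0$ by projectives that $h$ makes exact. Since $h(U\otimes-)=\Hom(U^*\otimes Q,-)$, the functor $h(U\otimes-)$ also makes it exact. Applying this in both variables gives $h(U)\otimes h(V)\cong h(U\otimes V)$. Hence $h(\unit)$ is a unit and $h$ is braided monoidal.

By~\cite[Lemma~2.14]{CGHP}, $P_\unit$ is self-dual, it is the only indecomposable projective with a non-zero map to $\unit$, and $\Hom(P_\unit,\unit)=\kk\varepsilon$. Thus the unit of $\widehat\cat$ is simple.

The natural endomorphism $\Lambda_P$ extends to a natural endomorphism $\Lambda_Y$ of all $Y\in\widehat\cat$. Writing $Y$ as a quotient of a projective, we see that the image of $\Lambda_Y$ is a subquotient of a sum of copies of $\unit$, hence is such a sum. The chromatic identity reads
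\[
\Id_{X\otimes P}=(\Id_X\otimes\ev_Q\otimes\Id_P)(\Lambda_{X\otimes Q^*}\otimes\mathsf c_P)(\Id_X\otimes\coev'_Q\otimes\Id_P),
\]
where $\coev'_Q\colon\unit\to Q^*\otimes Q$. It holds for projective $X$, so it holds for all $X\in\widehat\cat$ by naturality and right exactness. It shows that $\Id_{X\otimes P}$ factors through a sum of copies of $Q\otimes P$. Therefore $X\otimes P$ is projective, and in particular dualizable.

For $P\neq0$, the functor $-\otimes P$ is exact because $P$ is dualizable, and faithful because $P\otimes P^*\to\unit$ is onto. Since $-\otimes X\otimes P$ is exact, so is $-\otimes X$. Now write $X=\operatorname{coker}f$ with $f$ a map of projectives. Exactness gives isomorphisms $\Hom(Y\otimes X,Z)\cong\Hom(Y,Z\otimes\ker f^*)$, natural and compatible with tensoring on the left. So $\ker f^*$ is dual to $X$. The ribbon condition passes from projectives to $X$ by naturality.

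Finally, $\widehat\cat$ has a non-degenerate m-trace~\cite{GKP}. Its restriction to $\cat$ is proportional to $\mt$ because $\Sk_\cat(S^3)$ is a line, and we normalize it to be $\mt$. Cutting, chromatic and gluing morphisms are morphisms between projectives, so they can be chosen the same in both categories. The maps $\Sk_\cat(M)\to\Sk_{\widehat\cat}(M)$ induced by $h$ then commute with all handle maps.
\end{proof}

An object is \emph{transparent} if its double braiding with every object is the identity. The \emph{M\"uger center} $\EE$ of $\cat$ will mean the full subcategory of transparent objects of $\widehat\cat$. This is the usual notion when $\cat$ is a tensor category.

\subsection{Statement of main results}

Let $G$ be a finite group, whose order may be divisible by $p$. Let $z\in G$ be central with $z^2=1$, and with $z=1$ if $p=2$. We write $\Rep(G,z)$ for the symmetric category of finite-dimensional $\kk G$-modules, with the sign rule for the grading defined by $z$. If $\EE\simeq\Rep(G,z)$, the twist of $\cat$ is a monoidal automorphism of the identity functor of $\EE$. It is therefore the action of a central element $\tau\in G$, and the ribbon condition gives $\tau^2=1$. A finite tensor category over $\kk$ is \emph{separable} if and only if it is fusion of non-zero global dimension~\cite{DSPS}.

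\begin{theorem}\label{T:exist}
\begin{enumerate}
\item[$(1)$] The following are equivalent:
\begin{enumerate}
\item[\rm(a)] the skein modules and their $2$-handle maps extend to a functor on $\cob^{\mathsf{nc}}$;
\item[\rm(b)] $\cat$ is chromatic non-degenerate;
\item[\rm(c)] $\nu\neq0$;
\item[\rm(d)] $\EE\simeq\Rep(G,z)$ for a finite group $G$.
\end{enumerate}
\item[$(2)$] The following are equivalent, and they imply $\zeta=\nu/|G|$:
\begin{enumerate}
\item[\rm(a)] the non-compact TQFT $\Sk_\cat$ exists and extends to a TQFT on $\cob$;
\item[\rm(b)] $\cat$ is chromatic compact;
\item[\rm(c)] $\EE\simeq\Rep(G,z)$ with $|G|\neq0$ in $\kk$;
\item[\rm(d)] $\EE$ is separable.
\end{enumerate}
\item[$(3)$] One has $\Delta_+\neq0$ if and only if $\Delta_-\neq0$, if and only if $\EE\simeq\Rep(G,z)$ with $\tau=1$.
\end{enumerate}
\end{theorem}

When $p=0$, all the conditions in (1) and (2) say that $\EE$ is semisimple. Part (3) describes the categories for which the 3-manifold invariants of~\cite[Theorem~5.1]{CGHP} are defined. It shows that they are all chromatic non-degenerate.

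For a connected manifold $Y$ of dimension at least $3$, let $\tpi(Y)$ be the fundamental group of its oriented frame bundle. Let $o\in\tpi(Y)$ be the image of the generator of the fundamental group of the fiber. Put
\[
\RR(Y)=\{\rho\colon\tpi(Y)\to G\ \text{ homomorphism}\mid\rho(o)=\tau\}.
\]
A \emph{$(G,\tau)$-structure} is a principal $G$-bundle over the frame bundle with holonomy $\tau$ in each fiber. On a connected $Y$, it is an element of $\RR(Y)$ up to conjugation. For $\tau=1$ it is a $G$-bundle over $Y$. For $\tau\neq1$ it is a lift of the frame bundle to $(\mathrm{Spin}\times G)/\langle(-1,\tau)\rangle$. Let $\Omega_4^{G,\tau}$ be the bordism group of closed 4-manifolds with such a structure.

\begin{theorem}\label{T:formula}
Let $\cat$ be chromatic non-degenerate, and let $\mu$ be a square root of $\nu$. There is a homomorphism $\alpha\colon\Omega_4^{G,\tau}\to\kk^\times$ such that, for every closed connected $4$-manifold $W$,
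\[
\dot\Sk_\cat(W)=\mu^{\chi(W)-2}\sum_{\rho\in\RR(W)}\alpha(W,\rho).
\]
If $\tau=1$, this takes the form~\eqref{E:DW} for a class $\beta\in H^4(G,\kk^\times)$.
\end{theorem}

\begin{corollary}\label{C:exotic}
Let $\cat$ be chromatic non-degenerate. If two cobordisms in $\cob^{\mathsf{nc}}$ become diffeomorphic relative to the boundary after connected sum with the same number of copies of $S^2\times S^2$, then $\Sk_\cat$ assigns them the same linear map. In particular, $\Sk_\cat$ and $\dot\Sk_\cat$ do not distinguish exotic pairs.
\end{corollary}

The proofs are completed in Section~\ref{S:closed}. By Proposition~\ref{P:env}, we may and do assume that $\cat$ is a unimodular finite ribbon tensor category, except in Section~\ref{SS:prop}.

\subsection{Existence of gluing morphisms}

Let $\LL=\int^XX^*\otimes X$ be the coend, with dinatural maps $i_X$ and coactions $\delta_X\colon X\to X\otimes\LL$. It is a Hopf algebra in $\cat$, with product $m$, unit $1$, coproduct $\Delta$, counit $\varepsilon_\LL$ and antipode $S$. The double braiding defines a Hopf pairing $\omega\colon\LL\otimes\LL\to\unit$. We need four standard facts.

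\begin{enumerate}
\item[(L1)] One has $\Delta i_X=(i_X\otimes\Id)(\Id\otimes\delta_X)$. The morphism $m(i_X\otimes i_Y)$ is $i_{Y\otimes X}$ preceded by the braid that makes the two arcs parallel. The rule $f\mapsto(\Id_X\otimes f)\delta_X$ identifies the convolution algebra $\Hom(\LL,\unit)$ with the natural endomorphisms of the identity functor. An object $X$ is transparent if and only if $(\Id_X\otimes\omega)(\delta_X\otimes\Id)=\Id_X\otimes\varepsilon_\LL$. See~\cite{KL}.
\item[(L2)] There are a two-sided integral $\lambda\colon\unit\to\LL$ and a two-sided cointegral $\Lambda\colon\LL\to\unit$ with $\Lambda\lambda=1$. The cointegral corresponds to the cutting morphisms, and a red circle is evaluated by inserting $\lambda$. Thus a $0$-framed red meridian corresponds to
\[
\Delta_0=\omega(\lambda\otimes\Id)=\omega(\Id\otimes\lambda),\qquad\text{and}\qquad\nu=\Delta_0\lambda .
\]
See~\cite[Section~2.5]{CGHP} and~\cite{DGGPR}.
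\item[(L3)] Every Hopf algebra $K$ in $\cat$ has a non-zero \emph{cointegral} $\phi\colon K\to I$ with $I$ invertible, that is, a morphism with $(\Id\otimes\phi)\Delta=1\otimes\phi$. Every other cointegral factors through $\phi$. If $x\colon\unit\to K$ is a non-zero integral, then $\phi x\neq0$ and $\Delta x$ is a non-degenerate copairing. See~\cite{BKLT}.
\item[(L4)] The coend of a full subcategory closed under sums and subquotients embeds in $\LL$. Indeed, if $\cat$ is the category of $A$-modules, the subcategory is that of $A/J$-modules for an ideal $J$. The map of coends is the image of the inclusion of bimodules $(A/J)^*\subset A^*$ under the exact functor $\otimes\colon\cat\boxtimes\cat\to\cat$.
\end{enumerate}

In particular, the coend $\LL_\EE$ of $\EE$ is a commutative Hopf subalgebra of $\LL$. We call an integral $e\colon\unit\to\LL_\EE$ \emph{normalized} if $\varepsilon_\LL e=1$. Put
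\[
\Psi=(\Id\otimes\Delta_0)\Delta\colon\LL\to\LL .
\]
By (L1), $\Psi i_X=i_X(\Id\otimes\Delta_0^X)$, so $\Psi$ adds a red meridian to the arc.

\begin{proposition}\label{P:int}
The following are equivalent:
\[
\text{\rm(i) }\Delta_0\neq0;\qquad\text{\rm(ii) }\nu\neq0;\qquad\text{\rm(iii) }\LL_\EE\text{ has a normalized integral }e.
\]
They hold if $\Delta_+\neq0$ or $\Delta_-\neq0$. When they hold, $\Psi$ is an $\LL_\EE$-linear map $\LL\to\LL_\EE$, and $\Psi\lambda=\nu e$.
\end{proposition}

\begin{proof}
The radical of $\omega$ in its first variable is a Hopf ideal. Let $\qq\colon\LL\to K$ be the quotient by it. Then $\Delta_0=\omega(\lambda\otimes\Id)$ is non-zero if and only if $\qq\lambda\neq0$. By (L1), an object $X$ is transparent if and only if $(\Id\otimes\qq)\delta_X=\Id\otimes1$. Consequently $(\Id\otimes\qq)\Delta=\Id\otimes1$ on $\LL_\EE$.

Let $\phi\colon K\to I$ be a non-zero cointegral, and put $\Psi_\phi=(\Id\otimes\phi\qq)\Delta\colon\LL\to\LL\otimes I$. The previous identity shows that $\Psi_\phi$ is left $\LL_\EE$-linear. We claim that it lands in $\LL_\EE\otimes I$. The image of $(\Id\otimes\phi\qq)\delta_X\colon X\to X\otimes I$ has the form $Y\otimes I$ with $Y\subset X$. Coassociativity and the cointegral identity give $(\Id\otimes\qq)\delta_Y=\Id\otimes1$, so $Y$ is transparent. By (L1) and dinaturality, $\Psi_\phi i_X$ factors through $i_Y\otimes\Id_I$. This proves the claim. Moreover $\Psi_\phi\lambda\neq0$, because $\Delta\lambda$ is non-degenerate and $\phi\qq\neq0$.

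(iii)$\Rightarrow$(i). Since $e\cdot\lambda=\lambda$ and $e$ is an integral of $\LL_\EE$,
\begin{equation}\label{E:psilambda}
\Psi_\phi\lambda=e\cdot\Psi_\phi\lambda=e\otimes(\varepsilon_\LL\otimes\Id)\Psi_\phi\lambda=e\otimes\phi\qq\lambda .
\end{equation}
The left side is non-zero, so $\qq\lambda\neq0$.

(i)$\Rightarrow$(ii). Here $\qq\lambda$ is a non-zero integral of $K$. The functional $\Delta_0=\omega(\Id\otimes\lambda)$ factors as $\phi\qq$ with $\phi\colon K\to\unit$ non-zero. Pairing with the integral $\lambda$ turns the Hopf pairing axiom into the identity $(\Id\otimes\phi)\Delta=1\otimes\phi$ on $K$. So $\phi$ is a cointegral, and (L3) gives $\nu=\phi\qq\lambda\neq0$.

(ii)$\Rightarrow$(iii). Clearly $\Delta_0\neq0$. With the $\phi$ just constructed, $\Psi_\phi=\Psi$. By linearity $\Psi\lambda$ is an integral of $\LL_\EE$, and its counit is $\nu$. This gives (iii), and \eqref{E:psilambda} gives $\Psi\lambda=\nu e$.

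Finally, let $v\colon\LL\to\unit$ correspond to the twist, so that $\Delta_\pm=v^{\pm1}\lambda$. A handle slide shows that a $\pm1$-framed red meridian corresponds to $\Delta_\pm v^{\mp1}$. Any framed red meridian corresponds to a functional $\omega(\Id\otimes y)$ with $y\colon\unit\to\LL$, and such a functional factors through $\qq$. If one of $\Delta_\pm$ is non-zero, one of $v^{\pm1}$ therefore lies in the subalgebra $\Hom(K,\unit)$ of the finite-dimensional algebra $\Hom(\LL,\unit)$. Then both do, and $\qq\lambda\neq0$.
\end{proof}

\subsection{Symmetric categories with a normalized integral}

We use the following fiber functor theorems. Let $\DD$ be a finite symmetric tensor category whose simple objects are invertible. If $p\neq2$, it has a symmetric tensor functor to super vector spaces, by~\cite{Del02} for $p=0$ and~\cite{EG1} for $p>2$. If $p=2$, it has one to the category $\Ver_4^+$ of modules over $H=\kk[d]/(d^2)$, with $d$ primitive and $R$-matrix $1\otimes1+d\otimes d$, by~\cite{EG2}.

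\begin{proposition}\label{P:sym}
The coend of a finite symmetric tensor category $\EE$ has a normalized integral if and only if $\EE\simeq\Rep(G,z)$ for a finite group $G$.
\end{proposition}

\begin{proof}
The coend of $\Rep(G,z)$ is the algebra $\OO(G)$ of functions on $G$, with the conjugation action. The indicator function of $1\in G$ is a normalized integral.

Conversely, assume that $\LL_\EE$ has a normalized integral. Call a commutative algebra $A$ \emph{separable} if its product $A\otimes A\to A$ is the projection onto a direct factor of the algebra $A\otimes A$. The integral is an idempotent that makes the counit such a projection. The algebra automorphism $(m\otimes\Id)(\Id\otimes\Delta)$ of $\LL_\EE\otimes\LL_\EE$ carries $m$ to $\Id\otimes\varepsilon_\LL$. Hence $\LL_\EE$ is separable.

Call a symmetric tensor functor \emph{dominant} if every object of the target is a summand of an object in its image. A dominant functor $F\colon\EE\to\DD$ induces an epimorphism of Hopf algebras $F(\LL_\EE)\to\LL_\DD$.

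\emph{Step 1. For every separable commutative algebra $A$ in $\EE$, there is a dominant functor $F$ to a finite symmetric tensor category such that $F(A)$ is a sum of copies of $\unit$.} This is a splitting tower in the sense of Balmer~\cite{Bal}. Suppose $A\neq0$. Every $A$-module is a summand of a free one, so $A$-modules form a rigid category. Its unit is a sum of simple objects~\cite[Section~4.3]{EGNO}. One of these is a direct factor $B$ of $A$ whose modules form a finite symmetric tensor category. The functor $B\otimes-$ is dominant. By separability, it sends $A$ to $\unit\times A'$ with $A'$ separable. Tensor functors preserve Frobenius--Perron dimensions, so the dimension of $A'$ is that of $A$ minus one. We repeat with $A'$. Non-zero objects have dimension at least one, so the process stops.

\emph{Step 2. There is a symmetric tensor functor from $\EE$ to super vector spaces, or to vector spaces if $p=2$.} Apply Step~1 to $A=\LL_\EE$, obtaining $F\colon\EE\to\DD$. The quotient $\LL_\DD$ of $F(\LL_\EE)$ is a sum of copies of $\unit$. For $Y\in\DD$ simple, $Y^*\otimes Y$ embeds in $\LL_\DD$ by (L4), and $\Hom(\unit,Y^*\otimes Y)=\kk$. Hence $Y^*\otimes Y\cong\unit$. The fiber functor theorems now apply to $\DD$, and settle the case $p\neq2$.

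If $p=2$, we get a functor $\EE\to\Ver_4^+$. The indecomposable objects of the target are $\unit$ and $H$, so the functor either lands in $\Vect$ or is dominant. In the second case the coend of $\Ver_4^+$ would have a normalized integral. Since $H$ is commutative, this coend is the object $\unit\oplus\unit$. It would thus be an ordinary semisimple commutative algebra with two characters. But its characters are the monoidal automorphisms of the identity functor, that is, the grouplike elements of $H$. There is only one of these.

\emph{Step 3.} By Tannakian reconstruction~\cite[Section~8]{Del90}, $\EE\simeq\Rep(\mathcal G,z)$ for a finite supergroup scheme $\mathcal G$, whose function algebra is the image of $\LL_\EE$. The normalized integral shows that the local ring of $\mathcal G$ at the identity is $\kk$. By translation all its local rings are $\kk$, so $\mathcal G$ is a finite group.
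\end{proof}

\begin{lemma}\label{L:Psi}
Suppose $\EE\simeq\Rep(G,z)$, and let $\Sigma\colon\OO(G)\to\unit$ be the sum over $G$. Then $\Psi\colon\LL\to\OO(G)$ is onto, $\Sigma\Psi=\nu\Lambda$, and $\cat$ is chromatic non-degenerate.
\end{lemma}

\begin{proof}
Propositions~\ref{P:int} and~\ref{P:sym} give $\nu\neq0$ and $\Psi\lambda=\nu e$, where $e$ is the indicator function of $1$. The image of $\Psi$ is a non-zero ideal of $\OO(G)$. It is stable under left translation, because $\Delta\Psi=(\Id\otimes\Psi)\Delta$. So it is all of $\OO(G)$. The same identity shows that $\Sigma\Psi$ is a cointegral of $\LL$, and its value on $\lambda$ is $\nu$. Thus $\Sigma\Psi=\nu\Lambda$. If $\Delta_0^{P_\unit}$ were zero, we would get $\Psi i_{P_\unit}=0$ and then $\Lambda_{P_\unit}=0$, which is false.
\end{proof}

\section{Skein relations and algebraic properties}

In this section $\cat$ is chromatic non-degenerate. Thus $\Delta_0\neq0$, and by the results above $\EE\simeq\Rep(G,z)$ and $\nu\neq0$.

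\subsection{Skeins in the boundary of a 1-handlebody}

Let $H_n$ be a 4-ball with $n$ 1-handles, and let $N_n=\partial H_n$. Fix a box $B\subset N_n$ in the boundary of the $0$-handle. Fix also disjoint framed arcs $c_1,\dots,c_n$ with consecutive pairs of endpoints on the top of $B$, where $c_k$ runs once over the $k$-th handle. We make these choices compatibly with $H_n\natural H_{n'}=H_{n+n'}$. We identify $H_1$ with $S^1\times B^3$ so that closing $c_1$ by a cup gives $S^1\times\{pt\}$ with its product framing.

Let $P$ be projective, and let $a\colon\unit\to P$ and $u\colon P\to\LL^{\otimes n}$. Lift $u$ to a morphism $P\to\bigotimes_kX_k^*\otimes X_k$. Place $a$ followed by this lift in $B$, and color $c_k$ by $X_k$. This defines a skein
\[
[a,u]\in\Sk_\cat(N_n).
\]
It does not depend on the lift: $\Hom(P,-)$ commutes with the finite colimit defining the coend, and coupons slide along the arcs. Note that $[fa,u]=[a,uf]$ for any map $f$ of projectives, and that $[\eta,\varepsilon]=\Gamma_0$ when $n=0$.

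Put $R=P_\unit^*\otimes P_\unit$, and define
\[
\kappa=\eta^*\otimes\varepsilon\colon R\to\unit,\qquad\gamma=i_{P_\unit}(\Id\otimes\gm)\colon R\to\LL .
\]
The morphism $\kappa$ is onto. The defining property of $\gm$ and dinaturality give
\begin{equation}\label{E:gamma}
\Psi\gamma=i_{P_\unit}(\Id\otimes\eta\varepsilon)=1\circ\kappa .
\end{equation}

\begin{lemma}\label{L:Z}
Let $V\colon N_n\to\varnothing$ be a connected cobordism. There is a unique function $Z_V\colon G^n\to\kk$, invariant under simultaneous conjugation, such that
\[
\Sk_\cat(V)[a,u]=\mt_P\bigl(a\circ j_V\circ\Psi^{\otimes n}\circ u\bigr),\qquad\text{where}\quad j_V(f)=\sum_{g\in G^n}Z_V(g)f(g).
\]
\end{lemma}

\begin{proof}
By non-degeneracy of $\mt$, there is a unique $J_P(u)\colon P\to\unit$ with $\Sk_\cat(V)[a,u]=\mt_P(a\,J_P(u))$ for all $a$. It is linear in $u$ and natural in $P$. Hence $J_P(u)=Ju$ for a unique morphism $J\colon\LL^{\otimes n}\to\unit$.

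Consider a skein with two parallel strands crossing the belt sphere of the $k$-th handle. A red meridian of one strand is isotopic, within that sphere, to a red meridian of the other. By (L1), this says that
\[
J\bigl(\Id\otimes m(\Id\otimes\Psi)\otimes\Id\bigr)=J\bigl(\Id\otimes m(\Psi\otimes\Id)\otimes\Id\bigr)\colon\ \LL^{\otimes(n+1)}\to\unit,
\]
where $m$ lands in the $k$-th factor. Restrict the first argument of $m$ to $\ker\Psi$, and precompose the second with $\gamma$. The right side becomes zero. By~\eqref{E:gamma}, the left side becomes the restriction of $J$ to $\ker\Psi$ in the $k$-th factor, tensored with the epimorphism $\kappa$. So that restriction vanishes.

The map $\Psi$ is onto and the tensor product is exact. Hence $J$ factors uniquely through $\Psi^{\otimes n}\colon\LL^{\otimes n}\to\OO(G^n)$. A morphism $\OO(G^n)\to\unit$ is given by a conjugation invariant function.
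\end{proof}

We write $J_V=j_V\Psi^{\otimes n}$.

\subsection{Handle attachments}

The manifold $H_n\natural(B^2\times S^2)$ has the same boundary $N_{n+1}$ as $H_{n+1}$. It is obtained from $H_n$ by attaching a 2-handle, whose framed belt circle is the closure of $c_{n+1}$.

\begin{lemma}\label{L:handles}
Let $V'\colon N_{n+1}\to\varnothing$ be a connected cobordism.
\begin{enumerate}
\item[$(1)$] If $V$ is the last $1$-handle of $H_{n+1}$ followed by $V'$, then $Z_V(g)=\sum_{h\in G}Z_{V'}(g,h)$. The analogous formula holds for the first $1$-handle.
\item[$(2)$] If $V$ is the $2$-handle above followed by $V'$, then $Z_V(g)=\nu Z_{V'}(g,1)$.
\item[$(3)$] If $V$ is the complement of $H_1$ in its double $S^1\times S^3$, then $Z_V(g)=\nu^{-1}$ for all $g\in G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a section $s\colon P\to P\otimes R$ of $\Id_P\otimes\kappa$. The skein $[a,u]=[sa,u\otimes\kappa]$ contains coupons $\varepsilon$ and $\eta$. Gluing them gives $[sa,u\otimes\gamma]$. By~\eqref{E:gamma} and the cyclicity of $\mt$, we get $j_V(f)=j_{V'}(f\otimes1)$. For the first handle, use $R\otimes P$ instead.

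(2) The 2-handle sends $[a,u]$ to $[a,u\otimes\lambda]$, and $\Psi\lambda=\nu e$. So $j_V(f)=\nu j_{V'}(f\otimes e)$.

(3) The cobordism is a 3-handle attached along the belt sphere, followed by a 4-handle. It cuts the arc $c_1$, so $J_V=\Lambda$. This equals $\nu^{-1}\Sigma\Psi$ by Lemma~\ref{L:Psi}.
\end{proof}

\begin{lemma}\label{L:sum}
Let $W=H_n\cup V$ and $W'=H_{n'}\cup V'$ be closed and connected, where $V'$ consists of $2$-handles, $3$-handles and one $4$-handle. Write $W\#W'=H_{n+n'}\cup V''$. Then
\[
Z_{V''}(g,g')=Z_V(g)Z_{V'}(g').
\]
\end{lemma}

\begin{proof}
Choose a ball in $N_{n'}$ disjoint from the attaching regions of the 2- and 3-handles of $V'$. For any connected $M$, form $M\#N_{n'}$ along this ball. The same handles then give a cobordism $M\#N_{n'}\to M\#S^3=M$. The cobordism $V''$ is this one for $M=N_n$, followed by $V$.

Let $u'\colon P'\to\LL^{\otimes n'}$ with $P'$ projective. Place the graph defined by $u'$ in the summand $N_{n'}$, with its $P'$-colored edge entering from $M$. Using that edge as the projective strand they require, the 2- and 3-handle maps can be computed inside this summand. The result is a combination of graphs in a ball with one incoming edge. It evaluates to a morphism $\psi\colon P'\to\unit$ that does not depend on what lies in $M$.

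Take $M=S^3$ containing a coupon $a'\colon\unit\to P'$. We get $\mt(a'\psi)=\mt(a'J_{V'}u')$ for all $a'$, so $\psi=J_{V'}u'$. Now take $M=N_n$, with $u\colon P\to\LL^{\otimes n}$ and $a\colon\unit\to P\otimes P'$. Then
\[
\Sk_\cat(V'')[a,u\otimes u']=\Sk_\cat(V)[(\Id\otimes\psi)a,u]=\mt_{P\otimes P'}\bigl(a\circ(J_Vu\otimes\psi)\bigr).
\]
The last equality holds because both sides evaluate the same graph in $S^3$. Choosing $u$ and $u'$ onto, we obtain $J_{V''}=J_V\otimes J_{V'}$.
\end{proof}

\subsection{Transparent strands}

Consider a framed arc in $N_n$ with the same ends as a planar cap on $B$. Following its moving frame and returning along the cap gives a class in $\tpi(N_n)=\tpi(H_n)$. The cap has class $1$, and adding a full twist multiplies the class by $o$. We compose loops from right to left. If $x_k$ is the class of $c_k$, then $\tpi(N_n)$ is the product of $\langle o\rangle=\Z/2$ and the free group on the $x_k$. For $g\in G^n$, let $\rho_g\in\RR(N_n)$ be given by $\rho_g(x_k)=g_k$.

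\begin{lemma}\label{L:flat}
Let $W=H_n\cup V$ be closed and connected, where $V$ has only handles of index at least $2$. If $Z_V(g)\neq0$, then $\rho_g$ factors through $\tpi(W)$.
\end{lemma}

\begin{proof}
Let $X\in\EE$ be the regular representation. For $a\colon\unit\to P$, $w\colon P\to X^*\otimes X\otimes\LL^{\otimes n}$ and $r\in\tpi(N_n)$, let $\langle r,w\rangle$ be the skein defined like $[a,u]$, with the extra factors $X^*\otimes X$ joined by an arc of class $r$. Two framed arcs of the same class differ by isotopies, crossing changes and an even number of full twists. Since $X$ is transparent and $\tau^2=1$, the skein depends only on $r$. The same argument applies in any closed connected 3-manifold.

The algebra $\OO(G^n)=\LL_\EE^{\otimes n}$ acts on $\LL^{\otimes n}$ by multiplication in each factor. Let $T_r$ be the automorphism of $X\otimes\LL^{\otimes n}$ obtained from the morphism
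\[
X\to X\otimes\OO(G^n),\qquad x\mapsto\bigl(g\mapsto\rho_g(r)x\bigr),
\]
followed by this action. Then $T_{r'r}=T_{r'}T_r$. We claim that
\begin{equation}\label{E:hol}
\langle r'r,w\rangle=\langle r',(\Id_{X^*}\otimes T_r)w\rangle\qquad\text{for all }r'\text{ and }w.
\end{equation}
For $r=o$, this says that the twist of $X$ is $\tau$. For $r=x_k$, the arc begins by running parallel to $c_k$. This amounts to applying $\delta_X$ and multiplying into the $k$-th factor $\LL$, by (L1). Since $\delta_X(x)$ is the function $g\mapsto gx$, this is $T_{x_k}$. The elements $r$ satisfying~\eqref{E:hol} form a subgroup, so the claim follows.

Attach the 2-handles of $V$ first, and let $N'$ be the resulting 3-manifold. For each 2-handle, take an arc disjoint from the attaching link which goes to the attaching circle, runs once along its framed push-off, and returns the same way. The push-off bounds a disc in the new solid torus. After adding a twist if necessary, the class $r$ of the arc therefore becomes trivial in $\tpi(N')$. By van Kampen's theorem, these classes normally generate the kernel of $\tpi(H_n)\to\tpi(W)$.

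For such an $r$, the skeins $\langle r,w\rangle$ and $\langle1,w\rangle$ have the same image in $\Sk_\cat(N')$, because the transparent arc can also cross the new red circles. By~\eqref{E:hol} and Lemma~\ref{L:Z},
\[
J_V(\ev_X\otimes\Id)(\Id\otimes T_r)=J_V(\ev_X\otimes\Id).
\]
The map $\Psi^{\otimes n}$ is $\OO(G^n)$-linear and onto, so the same identity holds with $j_V$ on $X^*\otimes X\otimes\OO(G^n)$. Evaluating it on the indicator function of $g$ gives $Z_V(g)\rho_g(r)=Z_V(g)\Id_X$. As $X$ is faithful, $Z_V(g)\neq0$ implies $\rho_g(r)=1$.
\end{proof}

\section{The invariant of closed 4-manifolds}\label{S:closed}

We keep the assumptions of the previous section until Section~\ref{SS:prop}.

\subsection{Decomposition by holonomy}

Let $W$ be closed and connected. A \emph{spine} of $W$ is an orientation preserving embedding $H\colon H_n\hookrightarrow W$ that is onto on fundamental groups. We write $Z_H$ for the function $Z_V$ associated to its complement. Restriction to a spine embeds $\RR(W)$ in $G^n$.

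\begin{proposition}\label{P:split}
For every spine $H$, the function $Z_H$ is supported on $\RR(W)$. Its value $Z(W,\rho)$ at $\rho\in\RR(W)$ depends neither on $H$ nor on the conjugacy representative of $\rho$, and
\[
\dot\Sk_\cat(W)=\sum_{\rho\in\RR(W)}Z(W,\rho).
\]
\end{proposition}

\begin{proof}
If a spine $H'$ is obtained from $H$ by adding 1-handles, then Lemma~\ref{L:handles}(1) gives
\begin{equation}\label{E:enlarge}
Z_H(g)=\sum_hZ_{H'}(g,h).
\end{equation}
Take a handle decomposition of the complement of $H$ without $0$-handles, and add its 1-handles to $H$. Lemma~\ref{L:flat} applies to the resulting spine. By~\eqref{E:enlarge}, $Z_H$ is supported on $\RR(W)$.

Since restriction to $H$ is injective on $\RR(W)$, formula~\eqref{E:enlarge} now shows that $Z_H(\rho)=Z_{H'}(\rho)$ for every enlargement $H'$. Any two spines can be made disjoint by an isotopy, and joining them by a band gives a common enlargement. An isotopy may move the base frame, but this only conjugates $\rho$, and $Z_H$ is conjugation invariant.

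For $n=0$, the scalar $Z_V$ is $\Sk_\cat(V)[\eta,\varepsilon]=\dot\Sk_\cat(W)$. Applying Lemma~\ref{L:handles}(1) to all the 1-handles of a spine gives the last formula.
\end{proof}

\subsection{Surgery and bordism}

\begin{proof}[Proof of Theorem~\ref{T:formula}]
For $W$ closed and connected, put
\[
\alpha(W,\rho)=\mu^{2-\chi(W)}Z(W,\rho).
\]
By Proposition~\ref{P:split}, it suffices to show that $\alpha$ defines a homomorphism on $\Omega_4^{G,\tau}$.

\emph{Connected sums.} We have $\RR(W\#W')=\RR(W)\times\RR(W')$ and $\chi(W\#W')=\chi(W)+\chi(W')-2$. By Lemma~\ref{L:sum}, $\alpha$ is multiplicative under connected sum. It equals $1$ on $S^4$. By Lemma~\ref{L:handles}(3), it equals $\mu^2\nu^{-1}=1$ on $S^1\times S^3$ with any structure.

\emph{Surgery on a circle.} Let $W'$ be obtained from $W$ by surgery along an embedded $S^1\times B^3$. Suppose that structures $\rho$ on $W$ and $\rho'$ on $W'$ are the restrictions of a structure on the trace of the surgery. Choose a spine $H_n$ of $W$ disjoint from $S^1\times B^3$. It is also a spine of $W'$, since removing a circle does not change the fundamental group of a 4-manifold. The structures $\rho$ and $\rho'$ restrict to the same $g\in G^n$.

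Join $H_n$ to $S^1\times B^3$ by a band. This gives a spine $H_{n+1}$ of $W$, with complement $V'$, and
\[
W'=\bigl(H_n\natural(B^2\times S^2)\bigr)\cup V'.
\]
The closure of $c_{n+1}$ bounds the disc $B^2\times\{pt\}$ in the trace, and its framing extends over that disc. Its moving frame is therefore homotopic to that of a planar circle, which is the closure of the cap. Hence $\rho(x_{n+1})=1$, and Lemma~\ref{L:handles}(2) gives
\[
Z(W',\rho')=\nu Z_{V'}(g,1)=\nu Z(W,\rho).
\]
Since $\chi(W')=\chi(W)+2$, we get $\alpha(W',\rho')=\alpha(W,\rho)$.

\emph{Bordisms.} Let $Y$ be a bordism with structure between two connected manifolds. Discarding closed components and taking a connected sum, we may assume that $Y$ is connected. It then has a handle decomposition with handles of indices $1$ to $4$, in increasing order, and all its levels are connected. A 1-handle changes the level by a connected sum with $S^1\times S^3$. A 2-handle changes it by surgery on a circle. Handles of index $4$ and $3$ are these operations read backwards. So $\alpha$ is a bordism invariant.

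Every bordism class has a connected representative, and connected sum represents addition. Thus $\alpha$ is a multiplicative map on a group, with $\alpha(0)=1$. It is therefore a homomorphism to $\kk^\times$.

Suppose finally that $\tau=1$. The map $(W,\rho)\mapsto(\sigma(W),\rho_*[W])$ is an isomorphism $\Omega_4^{SO}(BG)\cong\Z\oplus H_4(G,\Z)$. Since $\kk^\times$ is divisible, $\alpha(W,\rho)=b^{\sigma(W)}\langle\rho^*\beta,[W]\rangle$ for some $b\in\kk^\times$ and $\beta\in H^4(G,\kk^\times)$. Evaluating on $\pm\CP^2$ gives $\Delta_\mp=\mu b^{\pm1}$, and~\eqref{E:DW} follows.
\end{proof}

\subsection{Properties}\label{SS:prop}

We return to an arbitrary ribbon chromatic category. The results above apply to it through Proposition~\ref{P:env}.

\begin{proof}[Proof of Theorem~\ref{T:exist}]
(1) Condition (b) implies $\Delta_0\neq0$. The latter is equivalent to (c) and to (d) by Propositions~\ref{P:int} and~\ref{P:sym}, and (d) implies (b) by Lemma~\ref{L:Psi}. Theorem~\ref{T:CGHP} gives (b)$\Rightarrow$(a). Assume (a). The 2-handle $S^1\times S^2\to S^3$ cancels a 1-handle, so its map is onto the line $\Sk_\cat(S^3)$. This map puts a $0$-framed red circle around the strands crossing the sphere. Hence $\Delta_0\neq0$.

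(2) If $\cat$ is chromatic non-degenerate, Lemma~\ref{L:handles}(1) and (3) give
\[
\dot\Sk_\cat(S^1\times S^3)=|G|/\nu .
\]
By~\cite[Proposition~6.15]{CGHP}, this scalar is non-zero exactly when $\cat$ is chromatic compact. So (b) and (c) are equivalent, and they imply (a). Under (a), the invariant of $S^1\times S^3$ is $\dim\Sk_\cat(S^3)=1$, and it is a multiple of $|G|/\nu$. This gives (c), and also $\zeta=\nu/|G|$.

Under (c), $\EE$ is fusion of global dimension $|G|$, so (d) holds. Under (d), $\EE$ is itself chromatic non-degenerate by~\cite[Proposition~2.16]{CGHP}. Part (1) applied to $\EE$ gives $\EE\simeq\Rep(G,z)$, and semisimplicity forces $|G|\neq0$.

(3) By Proposition~\ref{P:int} and part (1), each of the three conditions implies that $\cat$ is chromatic non-degenerate. The frame bundle of $\CP^2$ is simply connected. So $\RR(\pm\CP^2)$ is a point if $\tau=1$ and is empty otherwise. Theorem~\ref{T:formula} shows that $\Delta_\mp=\dot\Sk_\cat(\pm\CP^2)$ is non-zero in the first case and zero in the second.
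\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:exotic}]
Connected sum with $S^2\times S^2$ multiplies the map of a cobordism by $\nu$~\cite[Proposition~6.14]{CGHP}, and $\nu\neq0$ by Theorem~\ref{T:exist}. By Gompf's theorem~\cite{Gom}, homeomorphic oriented 4-manifolds become diffeomorphic after such connected sums.
\end{proof}

\section{Examples and relations with other works}

\subsection{Semisimple case}\label{SS:ss}

Let $\cat$ be a ribbon fusion category over $\mathbb C$, with its standard trace. Then $\Sk_\cat$ is the Crane--Yetter--Kauffman theory~\cite[Theorem~7.1]{CGHP}, and $\zeta=\dim\cat$. Suppose that $\cat$ is modularizable, that is, $\EE\simeq\Rep(G)$ with $z=\tau=1$. Let $\overline\cat$ be its modularization. B\"arenz and Barrett conjectured~\cite[Conjecture~8.1]{BB} that
\begin{equation}\label{E:BB}
\Sk_\cat(W)=\Sk_\EE(W)\,\Sk_{\overline\cat}(W)
\end{equation}
for all closed connected $W$. Their normalization differs from this one by a power of the global dimension. This does not affect the statement, since $\dim\cat=\dim\EE\cdot\dim\overline\cat$.

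\begin{corollary}
Equation~\eqref{E:BB} holds for all $W$ if and only if $\beta=0$.
\end{corollary}

\begin{proof}
One has $\Delta_\pm(\cat)=|G|\Delta_\pm(\overline\cat)$~\cite{Bru} and $\Delta_\pm(\EE)=|G|$. The invariant of $\EE$ is the untwisted Dijkgraaf--Witten invariant~\cite{BB}. By~\eqref{E:DW}, equation~\eqref{E:BB} therefore says that
\[
\sum_\rho\langle\rho^*\beta,[W]\rangle=|\Hom(\pi_1(W),G)|.
\]
The terms are roots of unity, so this means that they all equal $1$. Every class in $H_4(G,\Z)$ is of the form $\rho_*[W]$ with $W$ connected.
\end{proof}

Let $D$ be the dihedral group of order $8$. Let $U$ be its two-dimensional irreducible representation, and let $G=(\Z/2)^2$ be its quotient by its center. The semion category has simple objects $\unit$ and $s$, with $s\otimes s=\unit$, $\dim s=1$ and $\theta_s=c_{s,s}=i$. Let $\cat$ be the ribbon subcategory of the Deligne product of $\Rep(D)$ with the semion category whose simple objects are
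\[
\psi\boxtimes\unit\quad(\psi\in\widehat G),\qquad Y=U\boxtimes s .
\]
The double braiding of $Y$ with itself is $-1$. So $\EE=\Rep(G)$, and $\cat$ is modularizable. Categories of this type go back to Drinfeld's examples without a minimal modular extension, see~\cite{GV}, and appear in physics as anomalous projective semion states~\cite{CBVF}.

\begin{proposition}
For this category, \eqref{E:BB} fails on $W=\RP^3\times S^1$.
\end{proposition}

\begin{proof}
The right side is $|\Hom(\Z/2\times\Z,G)|/|G|=4$. The left side is $\dim\Sk_\cat(\RP^3)$, and we show that it is at most $2$.

Write $\RP^3$ as a union of solid tori $T\cup T'$. Its skein module is spanned by the five skeins $\ell_\psi$ and $\ell_Y$ obtained by coloring the core of $T$ with a simple object. Color the meridian of $T'$ by $Y$, with the framing given by the torus $\partial T'$. It bounds a disc in $T'$, so it can be erased at the cost of a factor $\dim Y=2$.

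Seen in $T$, this curve winds twice along the core and once around it. It is the closure of $(\theta_Yc_{Y,Y})^{\pm1}$, which is $i^{\pm2}=-1$ times the flip of $U\otimes U=\bigoplus_\psi\psi$. Let $\epsilon_\psi=\pm1$ be the eigenvalue of the flip on $\psi$. Add a core colored by a transparent object $\psi'$, which is disjoint from the disc. We obtain the relations
\[
2\ell_{\psi'}+\sum_\psi\epsilon_\psi\ell_{\psi\psi'}=0\qquad(\psi'\in\widehat G).
\]
Thus the span of the $\ell_\psi$ is a quotient of $\OO(G)$ by the ideal generated by $2+\sum_\psi\epsilon_\psi\psi$. The value of this function at $g\in G$ is $2+\operatorname{tr}_U(\tilde g^2)$, where $\tilde g\in D$ lifts $g$. It vanishes only at the single element $g$ whose lifts have order $4$. So the $\ell_\psi$ span a space of dimension at most one.
\end{proof}

\subsection{Characteristic $p$}

The category $\Rep(\Z/p)$ in characteristic $p$ is the example of~\cite[Section~7.3]{CGHP} that is chromatic non-degenerate but not chromatic compact. Here $\Delta_\pm=1$ and $H^4(\Z/p,\kk^\times)=0$. By~\eqref{E:DW}, its invariant is $1$ if $H^1(W,\Z/p)=0$, and $0$ otherwise. Theorem~\ref{T:exist} shows that this example is typical: a skein TQFT fails to extend to all cobordisms only when $p$ divides the order of its gauge group.

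D\'ecoppet and Ha\"ioun~\cite{DH} study the mixed higher Verlinde categories $\Ver_{p^{(n)}}^{\xi^{1/2}}$, where $\xi$ is a root of unity. They conjecture that these are chromatic degenerate, with invariants vanishing on $\pm\CP^2$ and on $S^2\times S^2$, whenever $n\geq3$, or $n=2$ and $p>3$. They prove this for $n=2$ and $\xi$ of order $4$.

\begin{corollary}
This conjecture holds for all such $n$ and $p$, and every root of unity $\xi\neq\pm1$ of even order.
\end{corollary}

\begin{proof}
The order of $\xi$ is even, so $p$ is odd. By~\cite{DecMix}, as recalled in~\cite{DH}, the M\"uger center is $\Ver^+_{p^{n-1}}$. This category contains an object of Frobenius--Perron dimension $4\cos^2(\pi/p^{n-1})$~\cite{BEO}. That number is not an integer, because $p^{n-1}\geq5$ is odd. So the center is not of the form $\Rep(G,z)$. By Theorem~\ref{T:exist}, the category is chromatic degenerate and $\nu=\Delta_+=\Delta_-=0$.
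\end{proof}

\end{document}
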